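\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\vio}{vio}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{An exact random Rado theorem for long equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The random Rado theorem locates, up to a constant factor, the density at which every colouring of a random set contains a monochromatic solution to a given linear equation. We determine this constant for equations with many variables in cyclic groups of prime order. Let $A_1,\dots,A_r$ be linear equations in $k\geq k_0(r)$ variables with the same number of symmetries; for two colours, $k\geq 13$ suffices. We prove that the property that every $r$-colouring of a random subset of $\Z_n$ has, for some $i$, a solution to $A_i$ in colour $i$ has a sharp threshold at $Cn^{-(k-2)/(k-1)}$, where $C$ does not depend on the prime $n$. The constant $C$ is given by the satisfiability threshold of a random hypergraph with independent edges. In the symmetric case this is the threshold for hypergraph $r$-colourability, and for two inequivalent equations it is the threshold for monotone random $k$-SAT.
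\end{abstract}

\maketitle

\section{Introduction}

Rado's theorem~\cite{rado} describes the systems of linear equations that have a monochromatic solution in every finite colouring of $\mathbb N$. Its random analogue asks how sparse a typical set can be and still have this property for a given number of colours. The order of magnitude of the answer has been known for some time. In this paper we find its asymptotic value for a large class of equations.

\subsection{Thresholds in the random Rado theorem}
A \emph{linear equation of length $k$} is an equation $a_1x_1+\dots+a_kx_k=b$ with integer coefficients in which every $a_i$ is non-zero. Given such equations $A_1,\dots,A_r$, a subset $S$ of an abelian group is \emph{$(A_1,\dots,A_r)$-Rado} if for every $r$-colouring of $S$ there is an $i\in[r]$ such that $A_i$ has a solution consisting of distinct elements of colour $i$. We write $S_p$ for the random set that contains each element of $S$ independently with probability $p$.

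The following result is due to R\"odl and Ruci\'nski~\cite{rr} and Friedgut, R\"odl and Schacht~\cite{frs} when the equations coincide. In general the $1$-statement is contained in the work of Aigner-Horev and Person~\cite{ap}, and the $0$-statement is due to Hancock and Treglown~\cite{ht}. These papers also treat systems of equations, and~\cite{ap,ht} allow different lengths.

\begin{theorem}\label{known}
Let $r\geq2$ and let $A_1,\dots,A_r$ be homogeneous partition regular equations of length $k\geq 3$, each having a solution in distinct positive integers. There are $c,C>0$ such that
\[
\lim_{n\to\infty}\mathbb P\big[[n]_p\text{ is $(A_1,\dots,A_r)$-Rado}\big]=
\begin{cases}0&\text{if }p\leq cn^{-(k-2)/(k-1)};\\ 1&\text{if }p\geq Cn^{-(k-2)/(k-1)}.\end{cases}
\]
\end{theorem}

Work on the gap between $c$ and $C$ has taken place in the cyclic group $\Z_n$. Friedgut, H\`an, Person and Schacht~\cite{fhps} showed that van der Waerden's theorem has a sharp threshold for two colours. Friedgut, Kuperwasser, Samotij and Schacht~\cite{fkss} extended this to any number of colours, and treated Schur's theorem for $n$ prime. More recently, Lee, Lee and Seo~\cite{lls} obtained sharp thresholds for density and multiplicity statements.

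All of these results replace $c$ and $C$ by $(1\pm\varepsilon)c(n)$ for an unknown bounded function $c(n)$. They neither identify $c(n)$ nor show that it converges. The convergence problem for Ramsey thresholds is raised for graphs in~\cite{fkss} and in~\cite[Problem~2.4]{conlon}. To our knowledge it has not been settled in the literature for any linear equation of length at least three.

\subsection{The exact threshold}
Call two equations \emph{equivalent} if one is a non-zero multiple of the other after permuting the variables. A \emph{symmetry} of an equation is a permutation of the variables that turns it into a multiple of itself. For example, an equation whose coefficients have distinct absolute values has exactly one symmetry.

We call the equivalence classes of $A_1,\dots,A_r$ \emph{types}. A type $T$ \emph{forbids} the colours $i$ with $A_i\in T$, so each colour is forbidden by exactly one type. In the hypergraphs below every edge has a type. A vertex colouring \emph{violates} an edge if all vertices of the edge receive the same colour and the type of the edge forbids this colour. A hypergraph is \emph{satisfiable} if some $r$-colouring violates no edge.

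Let $H_0=H_0(N,\alpha)$ be the random hypergraph with a Poisson$(N)$ number of vertices in which each $k$-set independently carries a Poisson$(\alpha k!/N^{k-1})$ number of edges of each type. So $H_0$ has about $\alpha N$ edges of each type. Our main result says that, for long equations, the arithmetic has no further effect on the threshold.

\begin{theorem}\label{main}
For every $r\geq2$ there is a $k_0$, with $k_0=13$ when $r=2$, such that the following holds. Let $k\geq k_0$ and let $A_1,\dots,A_r$ be linear equations of length $k$, each with exactly $g$ symmetries. Then there is a constant $0<\alpha_*\leq r^{k-1}\log r$ with the following properties.
\begin{enumerate}[{\rm(i)}]
\item As $N\to\infty$, the probability that $H_0(N,\alpha)$ is satisfiable tends to $1$ if $\alpha<\alpha_*$ and to $0$ if $\alpha>\alpha_*$.
\item Let $p_*:=(g\alpha_*)^{1/(k-1)}n^{-(k-2)/(k-1)}$. For every $\varepsilon>0$, as $n\to\infty$ through the primes,
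\[
\mathbb P\big[(\Z_n)_p\text{ is $(A_1,\dots,A_r)$-Rado}\big]\to
\begin{cases}0&\text{if }p\leq(1-\varepsilon)p_*;\\ 1&\text{if }p\geq(1+\varepsilon)p_*.\end{cases}
\]
\end{enumerate}
\end{theorem}

The equations need not be homogeneous or partition regular. If they all coincide, then the condition on symmetries is automatic and $\alpha_*$ is the $r$-colourability threshold of the random $k$-uniform hypergraph. Achlioptas and Moore~\cite{am} showed that for $r=2$ this threshold is $2^{k-1}\log2-O(1)$, which gives the following.

\begin{cor}
Let $A$ be a linear equation of length $k\geq13$ with $g$ symmetries. For $n$ prime, the property that $(\Z_n)_p$ is $(A,A)$-Rado has a sharp threshold at $Cn^{-(k-2)/(k-1)}$, where $C$ is independent of $n$ and $C^{k-1}/g=2^{k-1}\log 2-O(1)$ depends only on $k$.
\end{cor}

If $r=2$ and the equations are inequivalent, then $H_0$ is a random $k$-SAT formula with about $2\alpha N$ clauses, each all-positive or all-negative. The preprint~\cite{pol} reports that polarising the signs does not move the $k$-SAT threshold. This would identify $2\alpha_*$ with the classical threshold, which is known for large $k$~\cite{dss}; we do not use this fact.

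The main content of Theorem~\ref{main} is (ii). For hypergraph $2$-colouring, (i) is a theorem of Zakharov~\cite{zak}, which followed Carenini's resolution of the satisfiability conjecture~\cite{car}. Here (i) comes out of the proof of (ii). We stress that Theorem~\ref{main} does not cover short equations such as $x+y=z$, nor the ground set $[n]$. Its conclusion can fail when $n$ is composite; see Section~\ref{conc}.

The proof has two main steps. First we show that optimal colourings of the two models violate asymptotically the same number of edges. The obstacle is that a colouring of $(\Z_n)_p$, or the set on which several colourings agree, might correlate with a character of $\Z_n$. Such a correlation can only be passed to a vertex by its edges, and for a long equation it shrinks each time this happens. So it must vanish. Second, we show how to repair $o(N)$ violated edges.

In Section~\ref{sec:proof} we deduce Theorem~\ref{main} from four lemmas. Section~\ref{sec:tools} contains the tools needed for their proofs, which are given in Sections~\ref{sec:comp}--\ref{sec:rest}. We finish with some open problems in Section~\ref{conc}.

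\subsection{Notation}
We write w.h.p.\ for `with probability tending to $1$'. Logarithms are natural, and $e(x):=\exp(2\pi ix/n)$ for $x\in\Z_n$. Cycles are Berge cycles, so two edges with two common vertices form a cycle of length $2$. The \emph{links} of a vertex $v$ are the sets $f\setminus\{v\}$, where $f$ is an edge containing $v$. Deleting a vertex also deletes the edges that contain it. We write $\vio(H)$ for the least number of edges of $H$ violated by an $r$-colouring. We use the Mecke formula, the Poincar\'e inequality and the perturbation formula for Poisson processes as they appear in~\cite{lp}.

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

Fix $r$ and equations as in the theorem, and let $q$ be the number of types. Throughout, $k\geq13$.

\subsection{The models}
Given $\alpha>0$ and a large prime $n$, put $N:=(g\alpha n)^{1/(k-1)}$. For $t\in[0,1]$ define a hypergraph $H_t$ as follows. There is a Poisson$(N)$ number of vertices. Each vertex is \emph{arithmetic} with probability $t$ and \emph{free} otherwise, and each arithmetic vertex $v$ receives a uniformly random \emph{position} $x_v\in\Z_n$. These choices are independent.

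Fix one equation of each type. Every ordered $k$-tuple of distinct arithmetic vertices whose positions solve this equation gives an edge of that type, and tuples related by a symmetry give the same edge. Every $k$-set containing a free vertex carries independent edges as in $H_0$. Note that every $k$-set carries $\alpha k!/N^{k-1}$ edges of each type in expectation.

For $t=0$ we recover $H_0$. As $N^2=o(n)$, we can couple $H_1$ with $(\Z_n)_p$, where $p=N/n$, so that w.h.p.\ the positions are distinct and form the set $(\Z_n)_p$. Then $(\Z_n)_p$ is Rado precisely when $H_1$ is not satisfiable. Moreover $p=p_*$ corresponds to $\alpha=\alpha_*$.

We will also need colourings with some slack. For $\mu\in[0,1)$ declare each vertex of $H_t$ to be \emph{wild} independently with probability $\mu$. Form $H_t^\mu$ by discarding the edges with at least three wild vertices, and then removing the wild vertices from the vertex set and from all remaining edges.

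\begin{lemma}\label{model}
The limit $\mathrm v(\alpha):=\lim_{N\to\infty}\E\vio(H_0(N,\alpha))/N$ exists, and $\alpha_*:=\sup\{\alpha:\mathrm v(\alpha)=0\}$ lies in $(0,r^{k-1}\log r]$. If $\alpha<\alpha_*$, then $\E\vio(H_0^\mu)=o(N)$ for every sufficiently small $\mu>0$.
\end{lemma}

By monotonicity, it suffices to prove Theorem~\ref{main} when $\alpha_*/2\leq\alpha\leq1.005\alpha_*$. We assume this from now on, except in the proof of Lemma~\ref{model}.

Let $\psi(y):=\sin(\pi\min\{y,1/2\})/\pi$. If $r=2$, put $y_1:=y_2:=2$. If $r\geq3$, let $\gamma:=2r\psi(1/2r)<1$, so that $\psi(y)\leq\gamma y$ for all $y\geq1/2r$, and put
\[
y_1:=\gamma^{-1/3}\alpha_*^{-1/k}>1/r,\qquad y_2:=\gamma^{-1/3}y_1 .
\]
The length of the equations matters because
\begin{equation}\label{kappa}
\kappa:=k\alpha\,\psi(y_2)^{k-3}<1/2 .
\end{equation}
Indeed, for $r=2$ we have $2\kappa\leq0.7k2^k\pi^{3-k}<1$ when $k\geq13$. For $r\geq3$ we have $2\kappa\leq4kr^3\gamma^{(k-3)/3}<1$ when $k$ is large.

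Let $\beta>0$. If $r=2$ let $\varphi:=0$. Otherwise fix a smooth function $\varphi:\mathbb R^r\to[0,\infty)$, bounded together with its first two derivatives, which vanishes when all coordinates are at most $y_1$ and exceeds $\log r+\beta q\alpha+1$ when some coordinate exceeds $y_2$. For a colouring $\sigma$, let $\rho(\sigma)$ be the vector of the sizes of its colour classes divided by $N$. Define
\[
Z(H):=\sum_\sigma\exp\big(-\beta\cdot\#\{\text{edges of $H$ violated by }\sigma\}-N\varphi(\rho(\sigma))\big).
\]
The \emph{Gibbs measure} gives each colouring a probability proportional to its term in this sum.

\subsection{The comparison and repair lemmas}

\begin{lemma}[Comparison lemma]\label{comp}
For all fixed $\beta>0$ and $\mu\in[0,1)$ we have $\E\log Z(H_1^\mu)=\E\log Z(H_0^\mu)+o(N)$.
\end{lemma}

\begin{lemma}[Repair lemma]\label{repair}
Let $t\in\{0,1\}$. If $\E\vio(H_t^\mu)=o(N)$ for every sufficiently small $\mu>0$, then w.h.p.\ $H_t$ is satisfiable.
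\end{lemma}

The last lemma lets us ignore $\varphi$. It is trivial when $r=2$.

\begin{lemma}\label{large}
W.h.p.\ every set of more than $y_1N$ vertices spans at least $N$ edges of each type in $H_0$, and at least one edge of each type in $H_1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\alpha<\alpha_*$ and that $\mu>0$ is small. By Lemmas~\ref{model} and~\ref{large}, w.h.p.\ $H_0^\mu$ has a colouring with $o(N)$ violated edges on which $\varphi$ vanishes. So $\E\log Z(H_0^\mu)\geq-o(N)$, and Lemma~\ref{comp} gives
\[
-o(N)\leq\E\log Z(H_1^\mu)\leq N\log r-\beta\,\E\vio(H_1^\mu).
\]
As $\beta$ is arbitrary, $\E\vio(H_1^\mu)=o(N)$. By Lemma~\ref{repair}, w.h.p.\ both $H_0$ and $H_1$ are satisfiable.

Now suppose that $\alpha>\alpha_*$, and take $\mu=0$. Since $\mathrm v(\alpha)>0$, we can fix $\beta$ so that $\E\log Z(H_0)\leq-2N$ for large $N$. Then $\E\log Z(H_1)\leq-N$ by Lemma~\ref{comp}. Adding a vertex of degree $d$ changes $\log Z$ by $O(d+1)$, and adding an edge changes it by $O(1)$. So in both models the Poincar\'e inequality gives $\Var\log Z=O(N)$, and hence w.h.p.\ $Z<1$. By Lemma~\ref{large}, w.h.p.\ any colouring with no violated edge contributes $1$ to $Z$. So w.h.p.\ there is no such colouring.
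\end{proof}

\section{Local structure and counting}\label{sec:tools}

\subsection{Small subhypergraphs}
An edge on arithmetic vertices is given by a linear form in their positions. If $h$ such forms are linearly independent over $\Z_n$, then the corresponding edges are all present with probability $n^{-h}=\Theta(N^{-(k-1)h})$.

\begin{claim}\label{local}
Add a new vertex $v$ to $H_t$. For fixed $h$, the expected number of connected subhypergraphs with $h$ edges that contain $v$ is $O(1)$. The expected number of these that are not trees is $O(1/N)$.
\end{claim}

\begin{proof}
Order the edges so that the first contains $v$ and each later one meets an earlier one. Each edge brings at most $k-1$ new vertices, and the forms of the edges that bring a new vertex are independent. This gives the first bound.

If there is a cycle, consider the first edge that creates one. If it brings a new vertex, then it brings at most $k-2$, and we gain a factor $O(1/N)$. Otherwise we gain a factor $O(1/n)$. Indeed, a combination of at least two forms from a forest involves at least $2k-2>k$ variables, and for large $n$ two different edges with proportional forms cannot both be present.
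\end{proof}

So all moments of the degrees are bounded, and w.h.p.\ $H_t$ has $(1+o(1))q\alpha N$ edges by Chebyshev's inequality. By the method of moments, $H_t$ converges locally to the Galton--Watson hypertree in which each vertex has a Poisson$(k\alpha)$ number of child edges of each type.

The next proof starts from the recolouring argument of~\cite[Proposition~7.4]{rr} and~\cite[Claim~2.1]{ht}.

\begin{claim}\label{small}
Let $t\in\{0,1\}$. There is a $\delta>0$ such that w.h.p.\ every subhypergraph of $H_t$ with at most $\delta N$ vertices is satisfiable, even if one vertex may be omitted from each edge.
\end{claim}

\begin{proof}
Write $f'$ for what remains of an edge $f$. Take a minimal unsatisfiable family $\mathcal F$, and suppose that its edges cover $u$ vertices. For $f\in\mathcal F$ and $v\in f'$, take a colouring that violates only $f'$ and recolour $v$. This shows that there is an $f_v\in\mathcal F$ with $f'\cap f_v'=\{v\}$. In particular $|f\cap f_v|\leq3$.

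If $t=1$, let $\mathcal B\subseteq\mathcal F$ give a basis for the span of the forms; if $t=0$, let $\mathcal B:=\mathcal F$. Then $\mathcal B$ covers all $u$ vertices. Call a vertex \emph{private} if it lies in just one edge of $\mathcal B$. Suppose that $f\in\mathcal B$ has a private vertex $v\in f'$; this is impossible if $t=0$. The form of $f_v$ involves $v$, so its expansion in the basis uses $f$. Hence $f_v$ contains all private vertices of $f$.

So each edge of $\mathcal B$ has at most three private vertices, and $2u\leq(k+3)|\mathcal B|$. Put $h:=\lceil 2u/(k+3)\rceil$. The expected number of $u$-sets spanning $h$ independent edges is at most
\[
\frac{N^u}{u!}\cdot\frac{(Cu^k/N^{k-1})^h}{h!}\leq\big(C'(u/N)^{1/2}\big)^u
\]
for $u\leq N$ and constants $C,C'$, since $2(k-1)/(k+3)\geq3/2$. The sum over $1\leq u\leq\delta N$ is $o(1)$ if $\delta$ is small.
\end{proof}

\subsection{A counting lemma}
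Consider $M=(t+o(1))N$ vertices with independent uniform positions, where $t>0$, and a labelling $\lambda:[M]\to L$ by a fixed finite set $L$. A \emph{slot} $h$ consists of a type, an index $i\in[k]$ and labels $(c_l)_{l\neq i}$. An \emph{$h$-tuple at $x$} is a tuple of $k-1$ distinct vertices with these labels whose positions solve the equation of that type when $x_i=x$. Let $Y_{h_1,\dots,h_j}(x)$ count the sequences of pairwise disjoint tuples at $x$ with slots $h_1,\dots,h_j$.

Given functions $f_c:\Z_n\to[0,1]$ for $c\in L$, let $Y^f_h(x)$ be $M^{k-1}/n$ times the average of $\prod_{l\neq i}f_{c_l}(x_l)$ over all solutions with $x_i=x$. The next lemma is a dense model theorem in the spirit of Conlon and Gowers~\cite{cg}. Its proof uses the pinning argument of Montanari~\cite{mon}.

\begin{lemma}\label{count}
Fix $d$ and $\varepsilon>0$. W.h.p., for every labelling $\lambda$ there are functions $f_c$ with $\sum_cf_c=1$ such that, for all $\omega\in\Z_n$, $c\in L$, $j\leq d$ and slots $h_1,\dots,h_j$,
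\[
\Big|\frac1M\sum_{\lambda(v)=c}e(\omega x_v)-\E_xe(\omega x)f_c(x)\Big|\leq\varepsilon,\qquad
\Big|\E_xe(\omega x)\Big(Y_{h_1,\dots,h_j}(x)-\prod_{l\leq j}Y^f_{h_l}(x)\Big)\Big|\leq\varepsilon .
\]
\end{lemma}

\begin{proof}
Choose $\lambda$ to be a counterexample whenever one exists, and order the vertices at random. The pairs $(x_v,\lambda(v))$ are then exchangeable. Let $P_i$ denote the first $i$ pairs. The conditional entropies $\eta_i:=H(\lambda(i+1)\mid x_{i+1},P_i)$ are bounded and non-increasing. By the pigeonhole principle there is an $m$ with $M/\log M\leq m=o(M)$ and $\eta_m-\eta_{2m}=o(1)$. Define
\[
f_c(x):=\mathbb P[\lambda(m+1)=c\mid x_{m+1}=x,\ P_m],
\]
and let $\nu$ be the law of a uniform position $x$ with a label chosen according to $f(x)$.

As the positions are independent, $(M-i)I(x_{i+1};P_i)\leq i\log|L|$. Let $B$ be the block of pairs with indices in $(m,2m]$. Given $P_m$, its relative entropy with respect to $\nu^m$ has expectation
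\begin{equation}\label{kl}
\sum_{i=m}^{2m-1}\big(I(x_{i+1};P_i)+\eta_m-\eta_i\big)=o(m).
\end{equation}

Up to a bounded factor and an error of expectation $o(1)$, each quantity in the lemma has the form $U(R)-\int R\,d\nu^s$. Here $R$ is a function of $s$ pairs and $U(R)$ is its average over ordered $s$-tuples of distinct vertices. For the first quantity $s=1$ and $|R|\leq R_0:=1$. For the second $s=j(k-1)$ and $|R|\leq R_0$, where $R_0$ is $n^{j-1}$ times the indicator that the $j$ tuples are completed by the same position. In both cases $\E R_0=1$ for uniform positions. Among these $O(n)$ functions and their multiples by $\pm1,\pm\sqrt{-1}$, let $R^*$ maximise the real part of $U(R)-\int R\,d\nu^s$. It suffices to show that this maximum has expectation $o(1)$.

Given $P_m$ and the multiset of the other pairs, $R^*$ is determined and $B$ is a uniformly random sample of the other pairs. So the average $U_B(R^*)$ over tuples from $B$ has expectation $\E U(R^*)+O(m/M)$. Conditioning also on $R^*$ increases~\eqref{kl} by $O(\log n)=o(m)$.

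Marton's inequality~\cite{marton} says that a law with relative entropy $D$ with respect to a product of $m$ measures can be coupled with that product so that at most $\sqrt{mD/2}$ coordinates differ on average. So we may couple $B$ with a block $B'$ that has law $\nu^m$ given $(P_m,R^*)$, and that differs from $B$ in $o(m)$ places on average. Note that $\E U_{B'}(R^*)=\E\int R^*\,d\nu^s$.

Unconditionally, each of the two blocks has independent uniform positions. In either block let $d_v$ be the average of $R_0$ over the tuples that contain $v$. We claim that $\E d_v^2=O(1)$. Consider two such tuples, and suppose that exactly $h$ of the $j$ parts of the second lie inside the first. If $h\leq1$, the product of the two values of $R_0$ has mean $1$. If $h\geq2$, it has mean at most $n^{h-1}$, but such pairs form a proportion $O(m^{1-h(k-1)})=o(n^{1-h})$ of all pairs. This proves the claim. By the Cauchy--Schwarz inequality, $\E|U_B(R^*)-U_{B'}(R^*)|=o(1)$, as required.
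\end{proof}

\subsection{Passing to the limit}\label{sec:limit}
It is convenient to use Lemma~\ref{count} in an ultraproduct, as in~\cite{sz}. Fix a non-principal ultrafilter on the primes, and give the ultraproducts of the groups $\Z_n$ and of our probability spaces their Loeb measures. The characters $x\mapsto e(\omega x)$ of the limit group generate a $\sigma$-algebra $\K$ and form an orthonormal basis of $L^2(\K)$.

For a sequence of labellings, let $F_c\in L^2(\K)$ be the function with Fourier coefficients
\[
\widehat F_c(\omega):=\lim\frac1N\sum_{\lambda(v)=c}e(-\omega x_v).
\]
Write $\overline F_c$ for its mean. For a slot $h$ with equation $\sum a_lx_l=b$, define
\begin{equation}\label{Lambda}
\Lambda_h(x):=\alpha\sum_\omega e\big(\omega(b-a_ix)\big)\prod_{l\neq i}\widehat F_{c_l}(a_l\omega).
\end{equation}
For almost every outcome of the positions, the following hold for every sequence of labellings.
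\begin{enumerate}
\item[(D1)] $F_c\geq0$ and $\sum_cF_c=t$.
\item[(D2)] Add a vertex at a uniformly random position $x$, and sort its edges by their type and the multiset of labels on the link. Given $\K$, the resulting counts are independent Poisson variables, whose means are the sums of $\Lambda_h(x)$ over the corresponding slots.
\item[(D3)] If all labels of $h$ equal $c$, then $|\Lambda_h(x)-\alpha\overline F_c^{\,k-1}|\leq\alpha\,\psi(\overline F_c)^{k-3}\Var F_c$.
\end{enumerate}

To see this, let $\varepsilon\to0$ and $d\to\infty$ slowly in Lemma~\ref{count}. The first estimate gives $F_c=t\,\E[f_c\mid\K]$, and hence (D1). By Fourier inversion $Y_h^f$ becomes $g\Lambda_h$ in the limit; the infinitesimal Fourier coefficients do not contribute, by Parseval's identity and since $k-1\geq3$.

Each edge arises from $g$ tuples. By Claim~\ref{local}, the links at almost every $x$ are disjoint and their number has finite moments. So the second estimate of Lemma~\ref{count} identifies the conditional factorial moments of the counts, which gives (D2).

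Finally, as $n$ is prime, each non-trivial character is uniformly distributed on the circle. Since $0\leq F_c\leq1$, this gives $|\widehat F_c(\omega)|\leq\psi(\overline F_c)$ for $\omega\neq0$. Applying this to $k-3$ factors in~\eqref{Lambda}, and the Cauchy--Schwarz inequality to the other two, yields (D3).

\section{Proof of the comparison lemma}\label{sec:comp}

We use the cavity method of Aizenman, Sims and Starr~\cite{ass}, in the language of exchangeable arrays as in Panchenko~\cite{pan}. By the perturbation formula, $N^{-1}\frac{d}{dt}\E\log Z(H_t^\mu)$ is the expected gain in $\log Z$ from adding an arithmetic vertex minus the expected gain from adding a free vertex. This difference is bounded uniformly. So it suffices to fix $t\in(0,1)$ and show that it tends to $0$ along every non-principal ultrafilter. We work in the limit of Section~\ref{sec:limit}.

\subsection{Replicas and profiles}
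Let $\sigma^1,\sigma^2,\dots$ be independent samples from the Gibbs measure of $H_t^\mu$, called \emph{replicas}. The choice of $\varphi$ and the bound on the number of edges ensure that w.h.p.\ each colour class of $\sigma^j$ has size at most $y_2N$.

For $\ell\geq1$, label a vertex $v$ by $*$ if it is wild and by $(\sigma^1(v),\dots,\sigma^\ell(v))$ otherwise. Applied to the arithmetic vertices, this labelling gives functions $F_*$ and $F_c$ for $c\in[r]^\ell$. Wildness is independent of position, so $F_*$ is constant by Hoeffding's inequality and a union bound over $\omega$. Our aim is to show that
\[
V_\ell:=\sum_{c\in[r]^\ell}\Var F_c\in[0,1]
\]
vanishes almost surely.

From now on we record a link only by its type and its multiset of labels. By (D2), the links of a new arithmetic vertex at $x$ form a Poisson process given $\K$. Its intensity $\Lambda(x)$ is a sum of terms~\eqref{Lambda} and a constant that accounts for the edges containing a free vertex. The links of a new free vertex form a Poisson process with intensity $\overline\Lambda:=\E_x\Lambda(x)$.

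These objects are consistent as $\ell$ varies. So we may view $F(x)$ and $\Lambda(x)$ as finite measures on labels in $\{*\}\cup[r]^{\mathbb N}$ and on links with such labels. Call $(F(x),\Lambda(x))$ the \emph{profile} of $x$. The \emph{state} $S$ consists of the law of the profile of a random $x$, together with the vectors $\rho(\sigma^j)$. A \emph{random profile} $P=(F,\Lambda)$ is a sample from this law. We write $S_\ell$ and $P_\ell$ for the parts of $S$ and $P$ that concern the first $\ell$ replicas. The distribution of $S$ is invariant under permuting the replicas.

For $c\in[r]^\ell$, let $B_c$ be the set of links whose edge is violated in each of the first $\ell$ replicas when the new vertex is not wild and has label $c$. Slots containing $*$ contribute constants to $\Lambda(x)$. A link in $B_c$ without $*$ has all its labels equal to $c$, and its type is determined by $c$; so it comes from one of $k$ slots. Since $\overline F_c\leq y_2$, property (D3) gives
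\begin{equation}\label{mod}
|\Lambda(B_c)-\overline\Lambda(B_c)|\leq\kappa V_\ell .
\end{equation}

For a bounded exchangeable sequence $X_1,X_2,\dots$, write $\av X$ for the almost sure limit of its averages. We will often use that, inside an expectation, $\av X^m$ may be replaced by a product of $m$ terms with unused indices.

\subsection{The cavity identity}
Given the links of a new vertex that is not wild, define its weight for colour $i$ in replica $j$ by
\[
w_j(i):=\exp\big(-\partial_i\varphi(\rho(\sigma^j))-\beta\cdot\#\{\text{edges at the vertex violated by $\sigma^j$ and colour }i\}\big).
\]
Put $w_j:=\sum_iw_j(i)$.

An \emph{environment} is a bounded sequence $W_1,W_2,\dots$ of positive random variables with two properties. The distribution of $(S,W)$ is invariant under permuting the replicas, and for each $\ell$ the law of $(W_1,\dots,W_\ell)$ given $S$ depends only on $S_\ell$. One should think of $W$ as the reweighting caused by finitely many extra vertices and edges.

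\begin{claim}\label{cavity}
Let $W$ be an environment. Given $S$, and independently of $W$, take a random profile $P=(F,\Lambda)$ and a Poisson process of links with intensity $\Lambda$. Then for every bounded measurable $\Phi\geq0$,
\[
\E\sum_{c\in[r]^\ell}F_c\,\Phi(S_\ell,P_\ell,c)\prod_{j\leq\ell}\frac{W_j}{\av W}
=t(1-\mu)\,\E\sum_{c\in[r]^\ell}\Phi(S_\ell,P_\ell,c)\prod_{j\leq\ell}\frac{W_jw_j(c_j)}{\av{Ww}} .
\]
\end{claim}

\begin{proof}
First let $W=1$. We may assume that $\Phi$ is uniformly continuous. For $\eta>0$, multiply each Fourier coefficient of each $F_c$ by a continuous cutoff of its modulus, equal to $0$ below $\eta$ and to $1$ above $2\eta$. Let $\Phi^\eta$ be the result of evaluating $\Phi$ on the truncated profiles and the state they define. This makes sense for finite $n$. It involves boundedly many characters, and it changes by $o(1)$ when one vertex is added.

Consider the expectation of $N^{-1}\sum_v\Phi^\eta$, where $v$ ranges over the arithmetic vertices that are not wild and $\Phi^\eta$ is evaluated at the position and label of $v$. As a function of the position, $\Phi^\eta$ can be approximated uniformly by trigonometric polynomials of bounded complexity. So, by the definition of $F_c$, this expectation tends to the left-hand side with $\Phi^\eta$ in place of $\Phi$.

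By the Mecke formula, the same expectation is $t(1-\mu)$ times the expectation of $\Phi^\eta$ at an added vertex. The Gibbs measure with this vertex is obtained from the one without it by reweighting. Up to a factor $1+o(1)$, a replica $\sigma^j$ extended by colour $i$ receives weight $w_j(i)$ divided by the Gibbs average of $\sum_iw(i)$.

If the new vertex has degree at most $d$, this average lies in a compact subset of $(0,\infty)$. So its $(-\ell)$th power is approximated uniformly by polynomials, and each monomial is an expectation over further replicas. Degrees above $d$ contribute at most $\|\Phi\|_\infty$ times their probability. So by (D2) the limit is the right-hand side with $\Phi^\eta$ in place of $\Phi$. Letting $\eta\to0$ completes the case $W=1$.

In general, scale $W$ so that $W_j\leq1$, and expand
\[
\av W^{-\ell}=\sum_{m\geq0}\binom{\ell+m-1}{m}\av{1-W}^m .
\]
Replace $\av{1-W}^m$ by $\prod_{j=\ell+1}^{\ell+m}(1-W_j)$. Averaging over $W$ given $S$ now leaves a function of $S_{\ell+m}$, so the first case applies with $\ell+m$ replicas. On the right-hand side the factor $\av{1-W}^m$ becomes $(\av{(1-W)w}/\av w)^m$. Summing the series, whose terms are non-negative, gives the factor $(\av w/\av{Ww})^\ell$, as required.
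\end{proof}

\subsection{The contraction}
Put $z:=1-\exp(-\beta)$. For an environment $W$ define
\[
Q(W):=\sum_{\ell\geq1}\frac{z^\ell}{\ell}\,\E\Big[V_\ell\prod_{j\leq\ell}\frac{W_j}{\av W}\Big].
\]
The product has mean $1$, so $0\leq Q(W)\leq\beta$. Let $Q^*$ be the supremum of $Q$ over all environments.

\begin{claim}\label{contract}
$Q^*\leq2\kappa Q^*$.
\end{claim}

\begin{proof}
Fix an environment $W$ and $u\in[0,1]$. Take a random profile $(F,\Lambda)$, and define $w$ from a Poisson process of links with intensity $\overline\Lambda+u(\Lambda-\overline\Lambda)$. Independently of the links, choose a label $c'$ in one of two ways: according to $F$ (\emph{twin} choice), or according to $\overline F$ (\emph{independent} choice). In each case the missing mass $1-t$ is placed on $*$. Put
\[
w'_j(i):=w_j(i)\big(1-z\mathbf 1[c'_j=i]\big),\qquad W'_j:=W_j\sum_iw'_j(i),
\]
where the indicator is $0$ if $c'=*$. For either choice $W'$ is an environment. Let $G_{\rm twin}(u)$ and $G_{\rm ind}(u)$ be the two values of $\E\log(\av{W'}/\av W)$.

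Given $S$, we have $V_\ell=\E_P\sum_cF_c(F_c-\overline F_c)$. Apply Claim~\ref{cavity} with $\Phi=F_c$ and with $\Phi=\overline F_c$. These are the probabilities that $c'$ begins with $c$ under the two choices. So, for $u=1$, the two right-hand sides are $t(1-\mu)\E\,y^\ell$, where
\[
y:=\frac{\av{W\sum_iw(i)\mathbf 1[c'=i]}}{\av{Ww}}\qquad\text{and}\qquad 1-zy=\frac{\av{W'}}{\av{Ww}} .
\]
Since $\sum_\ell(zy)^\ell/\ell=-\log(1-zy)$, we obtain
\begin{equation}\label{twin}
Q(W)=t(1-\mu)\big(G_{\rm ind}(1)-G_{\rm twin}(1)\big).
\end{equation}
When $u=0$ the links do not depend on the profile. Averaging over the profile then shows that $G_{\rm ind}(0)=G_{\rm twin}(0)$.

It remains to bound the derivative of either function $G$. Adding a link $h$ multiplies $\av{W'}$ by $1-zy_h$, where $y_h$ is the proportion of the weight $\av{W'}$ on which the edge of $h$ is violated. By the perturbation formula and exchangeability,
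\begin{align*}
G'(u)&=\E\int\log(1-zy_h)\,(\Lambda-\overline\Lambda)(dh)\\
&=-\sum_{\ell\geq1}\frac{z^\ell}{\ell}\,\E\sum_{c\in[r]^\ell}\big(\Lambda(B_c)-\overline\Lambda(B_c)\big)\prod_{j\leq\ell}\frac{W_jw'_j(c_j)}{\av{W'}} .
\end{align*}
By~\eqref{mod}, $|G'(u)|\leq\kappa Q(W')\leq\kappa Q^*$. Together with~\eqref{twin}, this gives $Q(W)\leq2\kappa Q^*$.
\end{proof}

By~\eqref{kappa} and Claim~\ref{contract}, $Q^*=0$. Taking $W=1$ shows that almost surely $V_\ell=0$ for every $\ell$. So every $F_c$ is constant, and $\Lambda(x)=\overline\Lambda$.

Thus the links of a new arithmetic vertex and of a new free vertex have the same joint distribution with the state. In either case the gain in $\log Z$ is the logarithm of the Gibbs average of a weight determined by the links, by $\rho(\sigma)$ and by whether the vertex is wild. Its absolute value is $O(d+1)$, where $d$ is the degree. Approximating the logarithm by polynomials, as in the proof of Claim~\ref{cavity}, we see that the two expected gains have the same limit. This proves Lemma~\ref{comp}.\qed

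\section{Proof of the repair lemma}\label{sec:repair}

Write $H:=H_t$. We first delete $o(N)$ vertices so that the rest can be coloured. We then restore a fixed proportion of the deleted vertices in each of $O(\log N)$ rounds, using a fresh set of wild vertices each time. The argument for a single round is related to the resampling idea behind the spread lemma of Alweiss, Lovett, Wu and Zhang~\cite{alwz}.

\subsection{The rounds}
Choose a large constant $J$, then a small $\mu>0$, and then a small $\rho_1>0$. Put $m_1:=\lfloor\rho_1N\rfloor$. While $m_j\geq1$, define
\[
u_j:=\Big\lceil\frac{m_j}{2Jk}\Big\rceil,\qquad s_j:=\Big\lceil\frac{u_j}2\Big\rceil,\qquad m_{j+1}:=m_j-s_j,\qquad\theta_j:=\Big(\frac{m_j}N\Big)^{1/(8J)} .
\]
The $m_j$ decrease geometrically, so we reach $0$ after $O(\log N)$ rounds and $\sum_j\theta_j\leq\mu$. Independently give each vertex \emph{level} $j\geq1$ with probability $\theta_j$, level $0$ with probability $\mu-\sum_j\theta_j$, and level $-1$ otherwise. The vertices of non-negative level are the wild ones.

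Let $j\geq1$. If an edge $f$ has a vertex of level at least $j$, obtain $f^j$ by omitting its vertex of highest level, breaking ties by a fixed order. Otherwise let $f^j:=f$. So $f^j\subseteq f^{j+1}$.

A vertex is \emph{$j$-flawed} if it has level at least $j$, or has degree more than $J$, or lies in an edge of a cycle of length at most $3$. It is \emph{$j$-admissible} if no $j$-flawed vertex is within distance $2$ of it. Let $\mathcal E_j$ be the following event: after deleting at most $m_j$ vertices, all $j$-admissible in $H$, there is a colouring that violates no $f^j$. When $m_j=0$, this event implies that $H$ is satisfiable. So the next two claims prove Lemma~\ref{repair}.

\begin{claim}\label{start}
W.h.p.\ $\mathcal E_1$ holds.
\end{claim}

\begin{claim}\label{step}
W.h.p.\ there is no $j$ for which $\mathcal E_j$ holds and $\mathcal E_{j+1}$ fails.
\end{claim}

\subsection{Proof of Claim~\ref{start}}
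Let $U$ be the set of vertices within distance $2$ of a vertex that is wild or $1$-flawed. We show first that, in the local limit, the component of the root in $H[U]$ is almost surely finite.

The expected number of paths of length $L$ from the root is at most $(qk^2\alpha)^L$. Given such a path, the events that its joints lie in $U$ are independent for joints at distance at least $7$. Each has probability at most some $\eta$, where $\eta\to0$ as $J\to\infty$ and $\mu\to0$. So the expected number of these paths inside $U$ is at most $(qk^2\alpha)^L\eta^{\lfloor L/7\rfloor}$, which tends to $0$.

It follows that, w.h.p., all but $o(N)$ vertices of $U$ lie in tree components of $H[U]$. It also follows that the union of any $o(N)$ components has size $o(N)$.

By assumption, w.h.p.\ we can colour $H^\mu$ with $o(N)$ violated edges. Each edge $f$ with at least three wild vertices lies in $U$, and $f^1$ contains at least two wild vertices. Working outwards in each tree component, colour the wild vertices so that each such $f^1$ receives two colours. Colour any remaining wild vertices arbitrarily. Now only $o(N)$ of the sets $f^1$ are violated.

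Let $U'$ be the union of those components of $H[U]$ that contain a violated edge. Then $|U'|=o(N)$. By Claim~\ref{small} we can recolour $U'$ so that no $f^1$ with $f\subseteq U'$ is violated. As the degrees have bounded second moment, only $o(N)$ edges meet $U'$. So there are still $o(N)$ violated edges, and each of them now has a vertex outside $U$. Such vertices are $1$-admissible, and we delete one from each violated edge.\qed

\subsection{Proof of Claim~\ref{step}}
Condition on the number $M$ of vertices; we may assume that $M\leq2N$. Fix $j$, and write $u:=u_j$, $s:=s_j$ and $\theta:=\theta_j$. Suppose that $\mathcal E_j$ holds with deleted set $D$ and that $\mathcal E_{j+1}$ fails. Then $|D|>m_{j+1}$, so $|D|\geq m_j/2$. The vertices of $D$ have degree at most $J$, so $D$ contains a set $I$ of $u$ pairwise non-adjacent vertices.

We fix $I$ and bound the probability that this happens. Condition on $G:=H-I$ and on all levels that exceed $j$. Each remaining vertex then has level $j$ independently, with probability between $\theta$ and $2\theta$.

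The \emph{datum} of a vertex of $I$ is its position if $t=1$, and its family of links inside $G$ if $t=0$. The data are independent of each other and of $G$ and the levels. We refer to probabilities of sets of data as \emph{densities}. For a sequence $x$ of $u$ data, let $G+x$ be the resulting hypergraph; if $t=0$ we give it no edge with two vertices in $I$.

Let $\X$ be the set of $x$ such that, in $G+x$, the vertices of $I$ are $(j+1)$-admissible and pairwise non-adjacent, and $\mathcal E_{j+1}$ fails. This set is determined by the conditioning, and the true data lie in it. Call a datum \emph{clean} if a single vertex added to $G$ with this datum is $(j+1)$-admissible. All entries of members of $\X$ are clean.

A vertex of $G$ is \emph{loose} if it has level $j$ and none of its neighbours in $G$ has level at least $j$. A datum is \emph{rescued} if each of its links inside $G$ contains a loose vertex.

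\smallskip
\noindent\emph{Step 1: if the event above occurs, then no member of $\X$ has $s$ rescued entries.}
Suppose that $x\in\X$ has $s$ rescued entries. Take the colouring given by $\mathcal E_j$, and use it on $G+x$. Recolour all loose vertices with colour $2$, and restore the $s$ rescued vertices with colour $1$.

If an edge $f$ of $G$ contains a loose vertex, then this vertex is the one omitted from $f^j$. So no $f^j$ in $G$ has changed colour. An edge at a restored vertex has no vertex of level above $j$, and it contains both colours. So no $f^{j+1}$ is violated.

The vertices of $D\setminus I$ are $(j+1)$-admissible in $G$. They remain so in $G+x$, since a new flaw or a new short path to a flaw would make a vertex of $I$ inadmissible. So $\mathcal E_{j+1}$ holds in $G+x$, a contradiction.

\smallskip
Put $\xi:=(u/N)^4$ and $\eta:=\theta^J/8$. Below, $c$ and $C$ are positive constants that may depend on $J$ but not on $j$ or $\rho_1$.

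\smallskip
\noindent\emph{Step 2: let $X$ be a fixed set of clean data of density at least $\xi$. The rescued data form a proportion at least $\eta$ of $X$, except with probability at most $\delta:=\exp(-c\theta^{2J}\xi^{1/(k-1)}N)$.}
The \emph{load} of a vertex is the proportion of $X$ that has it in a link. The loads sum to at most $Jk$. So the set $R$ of vertices with load above $KJk/N$ has size at most $N/K$. The data with a link inside $R$ have density $O(K^{1-k})$; for $t=1$ this is because each $(k-1)$-tuple is completed by at most $qk$ positions. Taking $K:=C\xi^{-1/(k-1)}$, these data form at most half of $X$.

For every other $x\in X$, choose one vertex outside $R$ from each link, and let $T_x$ be the set of these at most $J$ vertices. As $x$ is clean, they are distinct and pairwise non-adjacent. Moreover, they and their neighbours have degree at most $J$ and level at most $j$. So all vertices of $T_x$ are loose with probability at least $\theta^J(1-2\theta)^{J^2k}\geq\theta^J/2$.

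Let $Y$ be the proportion of $X$ for which this happens, so that $\E Y\geq2\eta$. Changing whether a vertex $v$ has level $j$ changes $Y$ by at most $c_v$, the proportion of $x$ for which $v$ is in $T_x$ or adjacent to it. We have $\sum_vc_v\leq J^2k$ and $c_v\leq K(Jk)^2/N$. Step 2 now follows from McDiarmid's inequality.

\smallskip
\noindent\emph{Step 3: if $\X$ has density above $(2\sqrt\xi)^u$, then some member of $\X$ has $s$ rescued entries, except with probability at most $s\delta\eta^{-s}$.}
Consider the tree of initial segments of sequences of data. A segment is \emph{$0$-rich} if it extends to a member of $\X$. For $i\geq1$ it is \emph{$i$-rich} if it has an $i$-rich child, or if its $(i-1)$-rich children have density at least $\xi$. In the second case we call it a \emph{branching} segment.

If a segment with $d$ missing entries is not $i$-rich, then its extensions in $\X$ have density at most $2^d\xi^{d-i+1}$. This follows by induction on $d$, treating separately the children that are $(i-1)$-rich. Since $u-s+1\geq u/2$, the empty segment is therefore $s$-rich.

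So there is a random descent from the empty segment to $\X$, independent of the vertices of level $j$, that passes through $s$ branching segments. At each of them it chooses a random child from a set of clean data of density at least $\xi$. Call a branching segment \emph{poor} if less than a proportion $\eta$ of this set is rescued. By Step 2, the descent meets a poor segment with probability at most $s\delta$.

Now fix the levels, and suppose that no member of $\X$ has $s$ rescued entries. A descent that chooses only rescued data at branching segments must then meet a poor segment. Hence the original descent does so with probability at least $\eta^s$. Markov's inequality completes Step 3.

\smallskip
We combine the three steps and sum over $I$. The probability that $\mathcal E_j$ holds and $\mathcal E_{j+1}$ fails is at most
\[
\binom Mu\Big((2\sqrt\xi)^u+s\delta\eta^{-s}\Big)\leq\Big(\frac{12u}N\Big)^u+\exp\Big(Cm_j\log\frac N{m_j}-c\Big(\frac{m_j}N\Big)^{7/12}N\Big).
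\]
Here we used that $1/4+4/(k-1)\leq7/12$. As $\rho_1$ is small, the last term is at most $\exp(-cN^{5/12}/2)$. Each value of $u$ occurs in at most $2Jk$ rounds, and $u\leq\rho_1N$. So the sum over all rounds is $o(1)$.\qed

\section{Proofs of Lemmas~\ref{model} and~\ref{large}}\label{sec:rest}

\subsection{Proof of Lemma~\ref{model}}
Given a hypergraph, call two vertices \emph{tied} if they have the same colour in every optimal colouring. Adding an edge of type $T$ increases $\vio$ precisely when the edge lies in one class of tied vertices and the colour of this class is always forbidden by $T$. Each class has this property for at most one type. So the sum over all types of the probability that a random edge of size $j$ increases $\vio$ is $\sum\rho^j$, up to $o(1)$. Here the sum is over the relative sizes $\rho$ of the classes with this property.

The limit exists by the interpolation of Bayati, Gamarnik and Tetali~\cite{bgt}. We may fix the number of vertices and sample the vertices of each edge with replacement, as this changes $\E\vio$ by $o(N)$ and makes the formula above exact. Split the vertices into two blocks. By the convexity of $\rho^k$, a random edge is at most as likely to increase $\vio$ as an edge inside a block chosen with probability proportional to its size. Replacing the edges one at a time shows that $\E\vio$ is subadditive in $N$, so Fekete's lemma applies.

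The function $\mathrm v$ is non-decreasing. For small $\alpha$ almost all vertices lie in tree components, so $\mathrm v(\alpha)=0$. Every fixed colouring violates a Poisson number of edges with mean at least $(\alpha r^{1-k}-o(1))N$. So a union bound gives $\mathrm v(\alpha)>0$ for $\alpha>r^{k-1}\log r$.

Now consider the model with a Poisson$(N)$ number of vertices and independent random edges of each type, where edges of size $k$ have density $a\leq\alpha_*$, and \emph{short} edges of sizes $k-1$ and $k-2$ each have density $u$. Let $h(a,u):=\E\vio/N$, and let $b_j$ be the expectation of $\sum\rho^j$. Up to $o(1)$ we have $\partial_ah=b_k$ and $\partial_uh=b_{k-1}+b_{k-2}$. We claim that, for a constant $C$ and every sufficiently small fixed $u>0$,
\begin{equation}\label{short}
b_{k-2}\leq Cb_{k-1}+o(1).
\end{equation}

Add a random edge of size $k-2$, and let $K$ be its component in the hypergraph of short edges. This hypergraph is subcritical. So w.h.p.\ $K$ is a tree and no edge of size $k$ meets it twice, and the number $d$ of edges of size $k$ that meet $K$ has bounded expectation.

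We can colour $K$ without violating its short edges. So the increase in $\vio$ is at most the increase caused by deleting $K$ and then adding, as edges of size $k-1$, the $d$ sets in which those edges leave $K$. Given $d$ and the shape of $K$, the hypergraph without $K$ is a sample of the same model, and these sets are uniformly random, up to $o(1)$ in total variation. Since $u>0$, adding boundedly many random short edges also changes the model by $o(1)$ in total variation. So each of the $d$ edges costs at most $b_{k-1}+o(1)$ on average, which proves~\eqref{short}.

By the Cauchy--Schwarz inequality, $b_{k-1}^2\leq b_{k-2}b_k$. Together with~\eqref{short}, this gives $b_{k-1}+b_{k-2}\leq C'b_k+o(1)$ for a constant $C'$. Integrating along a line segment, we get
\[
h(\alpha,u)\leq h(\alpha+C'u,0)+o(1)=o(1)
\]
whenever $u$ is small and $\alpha+C'u<\alpha_*$. Finally, $H_0^\mu$ is a model of this kind, in which edges of size $k$ have density at most $\alpha$ and short edges have density $O(\mu)$.\qed

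\subsection{Proof of Lemma~\ref{large}}
We may assume that $r\geq3$, that $k$ is large and that $y_1\leq1$. Note that $\alpha y_1^k\geq\gamma^{-k/3}/2$. Condition on there being $(1+o(1))N$ vertices. In $H_0$, a set of more than $y_1N$ vertices spans a Poisson number of edges of each type, with mean at least $\gamma^{-k/3}N/3$. The statement for $H_0$ follows by a union bound.

For $H_1$, fix a type and split the vertices into $k$ blocks of almost equal size. Let $I$ be a set of more than $y_1N$ vertices. For some block $B$, the set $I$ has at least $y_1N/2k$ vertices in $B$. It also has at least $yN$ vertices outside $B$, where $y:=y_1-2/k\geq1/2r$.

Apply (D2) and (D3) to the vertices outside $B$, with a label that marks a set of $\lfloor yN\rfloor$ of them. The intensity of links of the given type inside this set is everywhere at least
\[
k\alpha\big(y^{k-1}-(\gamma y)^{k-3}y\big)\geq\gamma^{-k/3}=:\lambda .
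\]
So w.h.p., for every such set, at most a proportion $2\exp(-\lambda)$ of all positions have no such link inside it. The positions in $B$ are independent of the others. Hence the probability that some $I$ spans no edge of the given type is at most
\[
o(1)+k2^{2N}\big(2\exp(-\lambda)\big)^{y_1N/2k}=o(1).\qed
\]

\section{Concluding remarks}\label{conc}

Some restriction on $n$ is necessary in Theorem~\ref{main}. Let $r=3$, let $k=2h+1$ be large, and let each equation be $x_1+\dots+x_{h+1}=y_1+\dots+y_h$. Suppose that $n$ is twice a prime. The odd residues contain no solution, so we may give them one colour and use the other two on the even residues.

By Theorem~\ref{main} for two colours and~\cite{am}, this succeeds w.h.p.\ when $p^{k-1}n^{k-2}\leq g4^{k-2}$. For prime $n$, the threshold satisfies $p_*^{k-1}n^{k-2}\leq g3^{k-1}\log3$. So the threshold constant does not converge as $n$ ranges over all integers.

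The ground set $[n]$ has structure of a similar kind, since a colouring may depend on $x/n$ and on residues to small moduli. Our argument does not apply there, and we would expect the constant to depend on the coefficients in a less simple way.

\begin{problem}
In the setting of Theorem~\ref{known}, is there a constant $C$ such that the Rado property of $[n]_p$ has a sharp threshold at $Cn^{-(k-2)/(k-1)}$?
\end{problem}

It would also be interesting to treat equations of different lengths, as in~\cite{ap,ht}, and short equations. For two colours, inequality~\eqref{kappa} is the main reason that we need $k\geq13$.

\begin{problem}
Does the conclusion of Theorem~\ref{main} hold with $r=2$ for the equations $x+y=z$ and $x+y=2z$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{am} D.~Achlioptas and C.~Moore, Random $k$-SAT: two moments suffice to cross a sharp threshold, \emph{SIAM J. Comput.} \textbf{36} (2006), 740--762.

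\bibitem{ap} E.~Aigner-Horev and Y.~Person, An asymmetric random Rado theorem: 1-statement, arXiv:1906.05614.

\bibitem{ass} M.~Aizenman, R.~Sims and S.~L.~Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, \emph{Phys. Rev. B} \textbf{68} (2003), 214403.

\bibitem{alwz} R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang, Improved bounds for the sunflower lemma, \emph{Ann. of Math.} \textbf{194} (2021), 795--815.

\bibitem{bgt} M.~Bayati, D.~Gamarnik and P.~Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs, \emph{Ann. Probab.} \textbf{41} (2013), 4080--4115.

\bibitem{car} G.~Carenini, Electronic Colloquium on Computational Complexity, Report 229 (2026).

\bibitem{conlon} D.~Conlon, Combinatorial theorems relative to sparse sets, arXiv:2608.01525.

\bibitem{cg} D.~Conlon and W.~T.~Gowers, Combinatorial theorems in sparse random sets, \emph{Ann. of Math.} \textbf{184} (2016), 367--454.

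\bibitem{dss} J.~Ding, A.~Sly and N.~Sun, Proof of the satisfiability conjecture for large $k$, \emph{Ann. of Math.} \textbf{196} (2022), 1--388.

\bibitem{fhps} E.~Friedgut, H.~H\`an, Y.~Person and M.~Schacht, A sharp threshold for van der Waerden's theorem in random subsets, \emph{Discrete Anal.} (2016), arXiv:1512.05921.

\bibitem{fkss} E.~Friedgut, E.~Kuperwasser, W.~Samotij and M.~Schacht, Sharp thresholds for Ramsey properties, arXiv:2207.13982.

\bibitem{frs} E.~Friedgut, V.~R\"odl and M.~Schacht, Ramsey properties of random discrete structures, \emph{Random Structures Algorithms} \textbf{37} (2010), 407--436.

\bibitem{ht} R.~Hancock and A.~Treglown, An asymmetric random Rado theorem for single equations: the $0$-statement, \emph{Random Structures Algorithms} \textbf{60} (2022), 529--550.

\bibitem{lp} G.~Last and M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2018.

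\bibitem{lls} H.~Lee, J.~Lee and J.~Seo, Combinatorial transference theorems with sharp thresholds, arXiv:2612.48913.

\bibitem{marton} K.~Marton, A simple proof of the blowing-up lemma, \emph{IEEE Trans. Inform. Theory} \textbf{32} (1986), 445--446.

\bibitem{mon} A.~Montanari, Estimating random variables from random sparse observations, \emph{European Trans. Telecommun.} \textbf{19} (2008), 385--403.

\bibitem{pan} D.~Panchenko, Spin glass models from the point of view of spin distributions, \emph{Ann. Probab.} \textbf{41} (2013), 1315--1361.

\bibitem{pol} \emph{Polarisation does not change the random $k$-SAT threshold}, preprint, arXiv:2612.50366.

\bibitem{rado} R.~Rado, Studien zur Kombinatorik, \emph{Math. Z.} \textbf{36} (1933), 424--480.

\bibitem{rr} V.~R\"odl and A.~Ruci\'nski, Rado partition theorem for random subsets of integers, \emph{Proc. London Math. Soc.} \textbf{74} (1997), 481--502.

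\bibitem{sz} B.~Szegedy, On higher order Fourier analysis, arXiv:1203.2260.

\bibitem{zak} P.~Zakharov, Threshold existence for random NAE-$k$-SAT and random hypergraph $2$-colourability, arXiv:2611.01338.

\end{thebibliography}

\end{document}
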